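\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\fc}{\mathfrak{c}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[The planar soliton of the 3D KP-II equation]{Stability of the planar soliton for the three-dimensional KP-II equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
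\begin{abstract}
We study the three-dimensional KP-II equation near the KdV soliton, viewed as a planar wave. We prove that every perturbation which is small in $H^k(\R^3)$, $k\ge3$, generates a global solution. This solution stays close to a soliton whose position and speed depend on the transverse variables, and the difference scatters to a free wave. No spatial decay and no zero mass constraint are imposed on the perturbation.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Presentation of the problem}
The KP-II equation
\begin{equation}\label{KP}
(u_t+u_{xxx}+6uu_x)_x+3\Delta_yu=0,\qquad x\in\R,\ y\in\R^n,
\end{equation}
describes long waves which travel in the $x$ direction and vary slowly across it. It models surface waves when $n=1$ and sound waves in a weakly dispersive medium when $n=2$. Among its solutions are the Korteweg-de Vries (KdV) solitons $\vp_c(x-ct)$, where
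\begin{equation}\label{sol}
\vp_c(x)=\frac c2\cosh^{-2}\Big(\frac{\sqrt c\,x}2\Big),\qquad \vp_c''-c\vp_c+3\vp_c^2=0 .
\end{equation}
Kadomtsev and Petviashvili \cite{KP} predicted that, with the sign chosen in \eqref{KP}, these waves survive perturbations depending on $y$. The linearized problem sees only the modulus of the transverse frequency, so its spectral stability \cite{Bu,APS} does not depend on $n$.

For $n=1$ much is known about the nonlinear problem. Molinet, Saut and Tzvetkov \cite{MST} proved global well-posedness around the soliton on $\R\times\mathbb T$ and on $\R^2$. Their idea on $\R^2$ is to estimate the quadratic term by Bourgain's method \cite{Bo}, and to let the Kato smoothing effect absorb the interaction with the non-decaying background. Stability was then proved on $\R\times\mathbb T$ by Mizumachi and Tzvetkov \cite{MT}. It was proved on $\R^2$ by Mizumachi \cite{M1,M2}, for perturbations which decay in $x$ or which are $x$-derivatives of $L^2$ functions. More recent two-dimensional results concern the B\"acklund transform \cite{Po}, resonant solitons \cite{M3}, and large data scattering on the zero background \cite{Ch}. In this dimension, global existence follows from the control of the $L^2$ norm.

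For $n=2$ that argument is lost. The $L^2$ norm lies half an $x$-derivative below the scaling, the energy has no sign, and no Lax pair or Miura map is known. On the zero background, local well-posedness was studied in \cite{Tz,ILM}, and Koch and Li \cite{KL} obtained global existence and scattering for small data in a critical space. To our knowledge, neither stability nor global existence has been proved near the planar soliton. The closest result we know in three dimensions is for another model, the Euler-Poisson system for ions, for which Rousset and Sun \cite{RS} treat planar waves of small amplitude under localized perturbations.

This paper settles both questions for \eqref{KP} with $n=2$. We do so by making the scheme of \cite{MST} global in time.

\subsection{Statement of the results}
By scaling we take $c=4$, and we write $\vp=\vp_4$. From now on $y\in\R^2$ and $\nabla=\nabla_y$. In the frame moving with the soliton, the problem reads
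\begin{equation}\label{eq}
u_t+Au+3\pa_x(u^2)=0,\qquad u(0)=\vp+v_0,\qquad A=\pa_x^3-4\pa_x+3\pa_x^{-1}\Delta_y .
\end{equation}
Solutions are real valued. They are understood through the Duhamel formula for $u-\vp$, with the unitary group $U(t)=e^{-tA}$.

Since $A$ is a skew-adjoint Fourier multiplier and $\vp$ is smooth and bounded, the classical energy method applies (see \cite{IN}). For $v_0\in H^k(\R^3)$, $k\ge3$, it gives a unique maximal solution with $u-\vp$ continuous in $H^k$. This solution depends continuously on $v_0$, keeps any additional Sobolev regularity of $v_0$, and can be continued as long as $\|u-\vp\|_{H^k}$ stays bounded. The same holds on the zero background.

\begin{thm}\label{theo1}
Let $k\ge3$ be an integer. There exist $\ve_0,C>0$ such that, if $\ve:=\|v_0\|_{H^k(\R^3)}\le\ve_0$, the solution of \eqref{eq} is global, with $u-\vp\in C(\R;H^k)$. Moreover, for $t\geq 0$,
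\begin{equation}\label{dec}
u(t,x,y)=\vp_{4+b(t,y)}\big(x-a(t,y)\big)+v(t,x,y),
\end{equation}
where $a$ and $b$ vanish at $t=0$ and are Lipschitz in $t$ with values in every $H^j(\R^2)$, and
\begin{gather}
\sup_{t\ge0}\big(\|v(t)\|_{H^k}+\|\nabla a(t)\|_{H^k}+\|b(t)\|_{H^k}\big)\le C\ve,\label{main1}\\
\int_0^\infty\Big(\|\nabla^2a\|_{L^2}^2+\|\nabla b\|_{L^2}^2+\sum_{|\beta|\le k}\|e^{-|x-a|}\pa^\beta v\|_{L^2}^2\Big)dt\le C\ve^2.\label{main2}
\end{gather}
\end{thm}

Our second theorem describes the solution for large times.

\begin{thm}\label{theo2}
In the setting of Theorem \ref{theo1}, there is $v_+\in H^k(\R^3)$ such that
$$
\|v(t)-U(t)v_+\|_{H^k}+\|\nabla a(t)\|_{L^\infty}+\|b(t)\|_{L^\infty}\longrightarrow0\qquad\text{as }t\to+\infty .
$$
In particular $u(t,x+a(t,y),y)\to\vp(x)$ uniformly on $\R^3$.
\end{thm}

As in \cite{MST}, we treat $\pa_x(v^2)$ by the resonance relation and bilinear $L^2$ estimates, and the terms containing the soliton by the smoothing effect. The smoothing must now hold for all times along the surface $x=a(t,y)$, whose height we cannot bound uniformly in time.

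The parameters $a,b$ essentially solve a viscous wave equation on $\R^2$. Its quadratic terms can be handled in $L^2$, like those of the two-dimensional Navier-Stokes equations. This is why no decay of $v_0$ is needed.

The main new difficulty is the mass shed by the soliton when its amplitude varies. It creates very low frequencies in $x$ which our bilinear estimate cannot sum. We remove them by a nonlocal corrector and by Lemma \ref{source}, and show that the removed terms act as short range potentials.

We borrow several other ideas. Global smoothing estimates were used for scattering near solitons of the quartic KdV equation in \cite{Ta,KM}. Our function spaces follow \cite{HHK,KL}, and the exponential weights come from \cite{PW}. The modulation at low transverse frequencies, and the splitting of $v$ into a small solution and a part that decays to the right, are due to Mizumachi \cite{M1,M2}, who also uses a (different, local) mass correction.

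\begin{rem}
The symmetry $(t,x)\mapsto(-t,-x)$ gives the same description for $t\le0$. The only trace of integrability in the proof is the explicit solution \eqref{explicit} of an ordinary differential equation. We do not claim that the condition $k\geq3$ is optimal.
\end{rem}

\subsection{Organization of the paper}
Section 2 contains a bilinear estimate which is uniform in time. In Section 3 we prove the smoothing effect along a moving surface and draw two consequences. Section 4 deals with the linearized equation. Theorems \ref{theo1} and \ref{theo2} are proved in Section 5.

\subsection{Notations}
The variables dual to $\bx=(x,y)$ are $(\xi,\eta)$. The derivatives $\pa^\beta$ and the Laplacian $\Delta$ are taken in $\bx$. We write $\langle s\rangle=(1+|s|^2)^{1/2}$ and $s\wedge s'=\min(s,s')$. Implicit constants may depend on the number of derivatives, but not on the time $T$. The space $L^p_TB$ is $L^p(0,T;B)$.

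The symbol of $U(t)$ is $e^{it\omega}$, with
$$
\omega=\xi^3+4\xi-3|\eta|^2/\xi,\qquad \pa_\xi\omega=3\xi^2+4+3|\eta|^2/\xi^2 .
$$
For $t\in\R$ we set $I_TF(t)=\int_{-\infty}^tU(t-s)1_{[0,T]}(s)F(s)\,ds$.

A function has \emph{frequency} $N\in2^\Z$ if its Fourier support lies in $N/2\le|\xi|\le2N$, and $P_N$ denotes the corresponding smooth Littlewood-Paley projection. Fix a Schwartz function $\theta$ with $\hat\theta=1$ on $[-\frac12,\frac12]$ and $\hat\theta=0$ outside $[-1,1]$. For $L>0$, put
$$
Q_{<L}f(t)=\int L\theta(Ls)U(s)f(t-s)\,ds,\qquad Q_{\ge L}=1-Q_{<L}.
$$
The function $\theta_1(s)=1_{s>0}-\int_{-\infty}^s\theta$ is bounded and rapidly decreasing, and
\begin{equation}\label{high}
Q_{\ge L}I_TF(t)=\int\theta_1(Ls)U(s)(1_{[0,T]}F)(t-s)\,ds,\qquad \|Q_{\ge L}I_TF\|_{L^2}\lesssim L^{-1}\|F\|_{L^2_TL^2}.
\end{equation}

For a right continuous $f:\R\to H^j$ we define
$$
\|f\|_{V^2H^j}=\sup_t\|f(t)\|_{H^j}+\sup_{t_0<\dots<t_m}\Big(\sum_i\|U(-t_i)f(t_i)-U(-t_{i-1})f(t_{i-1})\|_{H^j}^2\Big)^{1/2},
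$$
$$
\|f\|_{Y^j}=\sup_N\|P_Nf\|_{V^2H^j}+\sup_{N,L}\frac{L^{5/6}}{\kappa(N)}\|Q_{\ge L}P_Nf\|_{L^2_tH^j},\qquad \kappa(N)=\max\big(N^{\frac13+\frac1{72}},N^{\frac23}\big),
$$
and $\|f\|_{X^j}=\|f\|_{V^2H^j}+\|f\|_{Y^j}$. The excess $\frac56-\frac12$ plays the role of the exponent $b_1$ of \cite{MST}. Finally, $\mathcal C$ is the class of functions which are bounded and continuous from $\R$ to every $H^j$.

\section{A global in time bilinear estimate}
The estimate below controls the self-interaction of the radiation.

\begin{pro}\label{bil}
Let $k\ge3$, $f_1,f_2\in\mathcal C$, $g\in V^2L^2$ and $|\beta|\le k$. Then
\begin{equation}\label{bil1}
\|f_1f_2\|_{L^2_tH^k}\lesssim\|f_1\|_{Y^k}\|f_2\|_{Y^k}
\end{equation}
and
\begin{equation}\label{bil2}
\Big|\int_0^T\!\!\int_{\R^3}\pa_x\pa^\beta(f_1f_2)\,g\Big|\lesssim\|f_1\|_{Y^k}\|f_2\|_{Y^k}\|g\|_{V^2L^2}.
\end{equation}
\end{pro}

\subsection{Three preliminary lemmas}
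The first one is taken from \cite[Section 2]{HHK}.

\begin{lem}\label{V2}
The operators $Q_{<L}$ are bounded on $V^2H^j$ uniformly in $L$, and
$$\|Q_{\ge L}f\|_{L^2_tH^j}\lesssim L^{-1/2}\|f\|_{V^2H^j}.$$
Every $f\in V^2H^j$ is a uniformly convergent sum $\sum_{n\ge0}f^{(n)}$, where $f^{(n)}=\sum_i1_{J_i}(t)U(t)g_i$, the $J_i$ are $O(4^n)$ disjoint intervals, and $\|g_i\|_{H^j}\lesssim2^{-n}\|f\|_{V^2H^j}$.
\end{lem}

\begin{lem}\label{basic}
If $f_1,f_2$ have frequencies $N_1,N_2$, then
$$
\|f_1f_2\|_{L^2}\lesssim(N_1\wedge N_2)^{1/2}N_1^{1/3}N_2^{1/6}\|f_1\|_{V^2L^2}\|f_2\|_{V^2L^2}.
$$
For the part of $f_1f_2$ with $|\xi|\lesssim N_3$, the first factor can be replaced by $N_3^{1/2}$. For the product $f_1^{(n)}f_2^{(m)}$, the bound holds with an additional factor $2^{-(n+m)/3}$.
\end{lem}

\begin{proof}
For fixed $\xi$, the group $U(t)$ is, up to a phase, the Schr\"odinger group on $\R^2$ at time $3t/\xi$. Let $p>2$ and $\frac1p+\frac1q=\frac12$. Plancherel's theorem in $x$, Minkowski's inequality and the Strichartz estimates give
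$$\|U(t)g\|_{L^p_tL^q_yL^2_x}\lesssim N^{1/p}\|g\|_{L^2}$$
when $g$ has frequency $N$. Hence $\|f^{(n)}\|_{L^p_tL^q_yL^2_x}\lesssim N^{1/p}2^{-n(1-2/p)}\|f\|_{V^2L^2}$ when $f$ has frequency $N$. Now apply Bernstein's inequality in $x$ to a factor or to the product, and then H\"older's inequality with $(p,q)=(3,6)$ and $(6,3)$.
\end{proof}

For $M\le N$, we write $\fc(M,N)$ for any quantity such that
\begin{equation}\label{summable}
\fc(M,N)\lesssim\min\big(M^\delta\langle N\rangle^{C},\langle N\rangle^{-\delta}\big)
\end{equation}
for some fixed $\delta,C>0$. Such a quantity is summable over the dyadic numbers $M\le N$.

\begin{lem}\label{improved}
Let $f_1,f_2$ have frequencies $N_1,N_2$, with minimum $M$ and maximum $N$. Then
$$
\|f_1f_2\|_{L^2}\lesssim(M\wedge1)^{1/2}\,\fc(M,N)\|f_1\|_{V^2H^2}\|f_2\|_{V^2L^2}.
$$
\end{lem}

\begin{proof}
Normalize both norms to one. Lemma \ref{basic} gives the bound $M^{5/6}N^{1/6}\langle N_1\rangle^{-2}$. This always yields the first inequality in \eqref{summable}. It yields the second one if $N\le1$, or $N_1\ge N/8$, or $M\le N^{-2/3}$.

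We are left with $N\geq 1$ and $N^{-2/3}\le M=N_1\le N/8$. Write $f_1=f'+f''$, where $f'$ is the part with $|\eta|\ge MN/10$. Then $\|f'\|_{V^2L^2}\lesssim(MN)^{-1}$, so that
$$\|f'f_2\|_{L^2}\lesssim M^{-1/6}N^{-5/6}.$$

On the Fourier supports of $f''$ and $f_2$ we have
$$
\pa_\xi\omega(\xi_2,\eta_2)-\pa_\xi\omega(\xi_1,\eta_1)\ge\Big(\frac34-\frac3{16}-\frac3{25}\Big)N^2 .
$$
Let $g_1,g_2$ have these supports. For fixed $\eta_1,\eta_2$, the map
$$(\xi_1,\xi_2)\mapsto\big(\xi_1+\xi_2,\ \omega(\xi_1,\eta_1)+\omega(\xi_2,\eta_2)\big)$$
has Jacobian $\gtrsim N^2$ in modulus. It has bounded multiplicity because $\omega$ is rational. Minkowski's inequality in $\eta_1$ and Plancherel's theorem therefore give
$$
\|U(t)g_1\,U(t)g_2\|_{L^2}\lesssim N^{-1}\|\hat g_1\|_{L^1_\eta L^2_\xi}\|g_2\|_{L^2}\lesssim N^{-1}\|g_1\|_{H^2}\|g_2\|_{L^2}.
$$
Summing squares over the intervals of Lemma \ref{V2}, we get $\|f''^{(n)}f_2^{(m)}\|_{L^2}\lesssim N^{-1}$. We take the geometric mean with the last bound of Lemma \ref{basic} and sum in $n,m$. The result is
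$$\|f''f_2\|_{L^2}\lesssim(M\wedge1)^{5/12}N^{-5/12}.$$
As $M\ge N^{-2/3}$, both contributions are $\lesssim(M\wedge1)^{1/2}N^{-1/3}$.
\end{proof}

\subsection{Proof of Proposition \ref{bil}}
Since $\lfloor k/2\rfloor+2\le k$, the Leibniz rule reduces both estimates to their versions without $\pa^\beta$, under the normalization $\|f_1\|_{Y^2}=\|f_2\|_{Y^0}=\|g\|_{V^2L^2}=1$. Estimate \eqref{bil1} follows by summing Lemma \ref{improved}.

For \eqref{bil2}, put $f_3=1_{[0,T)}g$ and localize each $f_i$ at frequency $N_i$. Let $N$ be the largest of the three frequencies, and fix an index $i$ for which $N_i=M$ is the smallest. The other two frequencies are comparable to $N$. It suffices to bound the corresponding contribution $J$ by $\fc(M,N)$.

When the three vectors $(\xi_l,\eta_l)$ add up to zero, the resonance relation of \cite{Bo} reads
$$
\Big|\sum_{l=1}^3\omega(\xi_l,\eta_l)\Big|=3|\xi_1\xi_2\xi_3|+3\frac{|\xi_2\eta_1-\xi_1\eta_2|^2}{|\xi_1\xi_2\xi_3|}\gtrsim MN^2 .
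$$
Let $L$ be a small multiple of $MN^2$. The integral vanishes if all three factors carry $Q_{<L}$. We may thus assume that some factor $f_j$ carries $Q_{\ge L}$, and that the others carry $Q_{<L}$ or the identity. We estimate $Q_{\ge L}f_j$ in $L^2$, and the product of the other two, restricted to $|\xi|\lesssim N_j$, in $L^2$. The derivative $\pa_x$ costs a factor $N_3$.

\smallskip\noindent{\bf A.} $j\ne i$. Here $N_3L^{-1/2}\lesssim M^{-1/2}$. If $i=1$, Lemma \ref{improved} gives $J\lesssim\fc(M,N)$. Otherwise $N_1\sim N$, and Lemma \ref{basic} gives $J\lesssim M^{1/3}N^{1/6}\langle N\rangle^{-2}$.

\smallskip\noindent{\bf B.} $j=i=3$. By Lemma \ref{basic},
$$J\lesssim ML^{-1/2}M^{1/2}N^{1/2}\langle N\rangle^{-2}\lesssim M^{1/2}\langle N\rangle^{-2}.$$

\smallskip\noindent{\bf C.} $j=i\in\{1,2\}$. Lemmas \ref{V2} and \ref{basic} give $J\lesssim N^{1/2}$. Using instead the second part of the $Y$ norm, and $N_1\ge M$, we find
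$$
J\lesssim N\,L^{-5/6}\kappa(M)\,M^{1/2}N^{1/2}\langle M\rangle^{-2}\lesssim N^{-1/6}(M\wedge1)^{1/72}.
$$
This suffices for $N\ge1$. For $N\le1$, the geometric mean of the two bounds is $N^{1/6}M^{1/144}$. Proposition \ref{bil} is proved. \qed

\begin{coro}\label{cor}
We have
\begin{equation}\label{VtoX}
\|I_T\pa_xH\|_{X^k}\lesssim\|I_T\pa_xH\|_{V^2H^k}+\|H\|_{L^2_TH^k},
\end{equation}
and, for $f_1,f_2\in\mathcal C$,
\begin{equation}\label{bilX}
\|I_T\pa_x(f_1f_2)\|_{X^k}\lesssim\|f_1\|_{Y^k}\|f_2\|_{Y^k}.
\end{equation}
If $H$ is continuous in time with values in $H^{k+1}$, then $T\mapsto I_T\pa_xH$ is continuous in $X^k$.
\end{coro}

\begin{proof}
By Lemma \ref{V2} and \eqref{high}, $\|Q_{\ge L}P_NI_T\pa_xH\|_{L^2_tH^k}$ is bounded by the right side of \eqref{VtoX} times
$$\min(L^{-1/2},NL^{-1})\le L^{-5/6}N^{2/3}.$$
This proves \eqref{VtoX}. To get \eqref{bilX}, use \eqref{bil1}, and apply \eqref{bil2} to step functions $g=\sum_i1_{[t_{i-1},t_i)}U(t)g_i$ with $\sum\|g_i\|_{L^2}^2=1$. These are bounded in $V^2L^2$. Finally, for $|T-T'|\le1$, estimate \eqref{VtoX} gives
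$$\|(I_{T'}-I_T)\pa_xH\|_{X^k}\lesssim|T-T'|^{1/2}\sup_t\|H(t)\|_{H^{k+1}}.\qedhere$$
\end{proof}

\section{The smoothing effect along a moving surface}
In this section, $a$ is a real Lipschitz function on $[0,T]\times\R^2$ such that
\begin{equation}\label{adm}
|a_t|+|\nabla a|\le1/2 .
\end{equation}
We extend it to all times, keeping it constant in $t$ for $t\le0$ and for $t\ge T$. We set
$$
d=\langle x-a(t,y)\rangle,\qquad \|G\|_{s,j}=\sum_{|\beta|\le j}\|d^s\pa^\beta G\|_{L^2([0,T]\times\R^3)}.
$$
All constants are independent of $a$.

\subsection{The linear estimate}
The next lemma extends the smoothing estimate of \cite{Sa} and \cite[Lemma 4.1]{MST}. We prove it by a virial identity, as in \cite{dBM,M2}.

\begin{lem}\label{kato}
If $g\in H^\infty$ and $\hat g$ vanishes for small $|\xi|$, then $h=U(t)g$ satisfies
\begin{equation}\label{kato1}
\|h\|_{-2/3,0}+\|h_x\|_{-2/3,0}+\|\pa_x^{-1}\nabla h\|_{-2/3,0}\lesssim\|g\|_{L^2}.
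\end{equation}
Consequently, with $\sigma=1+|\xi|+|\eta|/|\xi|$,
\begin{equation}\label{kato2}
\|\sigma(D)I_TG\|_{V^2L^2}\lesssim\|G\|_{2/3,0},\qquad \|I_T\pa_xH\|_{X^k}\lesssim\|H\|_{2/3,k}.
\end{equation}
The first bound in \eqref{kato2} also holds for the Duhamel integral taken backwards from $T$.
\end{lem}

\begin{proof}
We may take $h$ real. Let $W=\pa_x^{-1}\nabla h$. The equation $h_t+Ah=0$ gives
$$
\pa_t(h^2)+\pa_x\big((h^2)_{xx}-3h_x^2-4h^2-3|W|^2\big)+6\nabla\cdot(hW)=0 .
$$
So, for a smooth bounded weight $\rho$ evaluated at $x-a$,
\begin{equation}\label{virial}
\frac d{dt}\int\rho h^2=-\int\rho'\big(3h_x^2+(4+a_t)h^2+3|W|^2+6h\,\nabla a\cdot W\big)+\int\rho'''h^2 .
\end{equation}
Choose $\rho'(s)=(9+s^2)^{-2/3}$, for which $|\rho'''|\le\rho'$. By \eqref{adm}, the right side is at most $-\int\rho'(h^2+h_x^2+|W|^2)$. Integration in time gives \eqref{kato1}.

By duality, for each interval $J\subset[0,T]$,
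$$\Big\|\sigma(D)\int_JU(-s)G(s)\,ds\Big\|_{L^2}\lesssim\|d^{2/3}G\|_{L^2(J\times\R^3)}.$$
Summing squares over disjoint intervals gives the $V^2$ bounds. The $X^k$ bound then follows from \eqref{VtoX}.
\end{proof}

\subsection{Small solutions}
Global existence for small data is known from \cite{KL}. We need it together with a smoothing estimate.

\begin{lem}\label{small}
Let $v_0\in H^\infty$ with $\ve=\|v_0\|_{H^k}$ small. The solution of
$$z_t+Az+3\pa_x(z^2)=0,\qquad z(0)=v_0$$
belongs to $C([0,\infty);H^\infty)$, and $\sup_{t\geq0}\|z(t)\|_{H^k}\lesssim\ve$. For every $T$ and every $a$ satisfying \eqref{adm}, there is a vector field $W$ such that
\begin{equation}\label{zloc}
\|z\|_{-2/3,k}+\|W\|_{-2/3,0}\lesssim\ve
\end{equation}
and, in the sense of distributions on $(0,T)\times\R^3$,
\begin{equation}\label{zeq}
z_t+z_{xxx}-4z_x+3(z^2)_x+3\nabla\cdot W=0 .
\end{equation}
\end{lem}

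\begin{proof}
For $T$ below the maximal time, let $z^T=U(t)v_0-3I_T\pa_x(z^2)$. This function equals $z$ on $[0,T]$. By Corollary \ref{cor}, $\|z^T\|_{X^k}$ is continuous in $T$, is $O(\ve)$ at $T=0$, and satisfies $\|z^T\|_{X^k}\lesssim\ve+\|z^T\|_{X^k}^2$. Hence it stays $O(\ve)$, and $z$ is global.

Let $B$ be the identity or a component of $1_{|D_x|>\delta}\,\pa_x^{-1}\nabla$, and let $\|G\|_{2/3,0}=1$. By Lemma \ref{kato}, the function
$$g(s)=1_{[0,T)}(s)\,B^*\int_s^TU(s-t)G(t)\,dt$$
is bounded in $V^2L^2$, uniformly in $\delta$. For $|\beta|\le k$, Duhamel's formula and \eqref{bil2} give
$$
\int_0^T\!\!\int(B\pa^\beta z)\,G=\int\pa^\beta v_0\,g(0)-3\int_0^T\!\!\int\pa_x\pa^\beta(z^2)\,g=O(\ve).
$$
We take for $W$ a weak limit of $1_{|D_x|>\delta}\,\pa_x^{-1}\nabla z$ as $\delta\to0$.
\end{proof}

\subsection{Sources which are not derivatives in $x$}
We introduce the norm
$$
\|p\|_\cP=\sum_{|\beta|\le k}\big(\|d^{2/3}\pa^\beta p\|_{L^2_TL^\infty}+\|d^{1/3}\pa^\beta p\|_{L^4_TL^4}\big).
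$$
Functions with finite $\cP$ norm act as short range potentials, since
\begin{equation}\label{pot}
\|pv\|_{2/3,k}\lesssim\|p\|_\cP\|v\|_{L^\infty_TH^k},\qquad\|p^2\|_{2/3,k}\lesssim\|p\|_\cP^2 .
\end{equation}
Two inequalities will serve to estimate this norm. The first is
\begin{equation}\label{interp}
\|d^{1/3}p\|_{L^4_TL^4}^2\le\|d^{2/3}p\|_{L^2_TL^\infty}\|p\|_{L^\infty_TL^2}.
\end{equation}
For the second, note that $d(t,\bx)\lesssim d(t-s,\bx')(\langle\bx-\bx'\rangle+|s|)$ and that $\|d^{2/3}G\|_{L^2_yL^1_x}\lesssim\|d^2G\|_{L^2}$. Hence, for any kernel $K$,
\begin{equation}\label{conv}
\|d(t)^{2/3}(K*G)\|_{L^\infty}\lesssim\big\|(\langle\bx\rangle+|s|)^{2/3}K\big\|_{L^2_yL^\infty_x}\,\|d(t-s)^2G\|_{L^2}.
\end{equation}

\begin{lem}\label{source}
Let $m$ be smooth and homogeneous of degree zero on $\R^3\setminus\{0\}$. Let $G\in C([0,T];H^\infty)$ and $f=I_T\,m(D)G$. There is $p\in\mathcal C$ such that
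$$
\|f\|_{V^2H^k}+\|f-p\|_{Y^k}+\|p\|_\cP\lesssim\|G\|_{2,k}.
$$
\end{lem}

\begin{proof}
The construction commutes with $\pa^\beta$, so we argue with $k=0$ and $\|G\|_{2,0}=1$. By Lemma \ref{kato}, $\|\sigma(D)f\|_{V^2L^2}\lesssim1$. By \eqref{high} and Bernstein's inequality,
\begin{equation}\label{src1}
\|Q_{\ge L}P_Mf\|_{L^2}\lesssim L^{-1}(M\wedge1)^{1/2}.
\end{equation}
Together with Lemma \ref{V2}, this bounds $\sum_{M\ge1}P_Mf$ in $Y^0$.

For $M<1$ put $S=M^{-1/24}$ and $L_M=M/S$. Let $P_M'=P_M\chi(D_y/(MS))$, where $\chi\in C_c^\infty(\R^2)$ equals one on the unit ball. Define
$$
p=\sum_{M<1}p_M,\qquad p_M=Q_{\ge L_M}P_M'f .
$$
Formula \eqref{high} writes $p$ as the integral over $[0,T]$ of uniformly bounded multipliers applied to $G$, so $p\in\mathcal C$.

\smallskip\noindent{\bf 1.} \emph{The bound on $f-p$.} We have
$$P_Mf-p_M=(P_M-P_M')f+Q_{<L_M}P_M'f,$$
and both terms are bounded in $V^2L^2$. On the Fourier support of the first one, $\sigma\gtrsim S$. Hence, by Lemma \ref{V2} and \eqref{src1},
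$$
\|Q_{\ge L}(P_M-P_M')f\|_{L^2}\lesssim(L^{-1/2}S^{-1})^{1/3}(L^{-1}M^{1/2})^{2/3}=L^{-5/6}\kappa(M).
$$
The second term is annihilated by $Q_{\ge L}$ if $L\ge2L_M$. For smaller $L$, Lemma \ref{V2} gives the bound $L^{-1/2}\lesssim L^{-5/6}L_M^{1/3}=L^{-5/6}\kappa(M)$.

\smallskip\noindent{\bf 2.} \emph{The bound on $p$.} Let $K_s$ be the kernel of $U(s)P_M'm(D)$. Its symbol is bounded and supported in $|\xi|\sim M$, $|\eta|\lesssim MS$, and its gradient is $O(M^{-1}+|s|S^2)$. We apply the inequality $\|K\|_{L^2_yL^\infty_x}\lesssim\|\hat K\|_{L^1_\xi L^2_\eta}$ to $K_s$ and to $\bx K_s$. H\"older's inequality then gives
$$
\big\|(\langle\bx\rangle+|s|)^{2/3}K_s\big\|_{L^2_yL^\infty_x}\lesssim M^2S\,(M^{-1}+|s|S^2)^{2/3}.
$$
By \eqref{high}, \eqref{conv} and Young's inequality in time,
$$
\|d^{2/3}p_M\|_{L^2_TL^\infty}\lesssim\int|\theta_1(L_Ms)|\,M^2S\,(M^{-1}+|s|S^2)^{2/3}ds\lesssim M^{1/3}S^4=M^{1/6}.
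$$
Since $\|p_M\|_{L^\infty_tL^2}\lesssim1$, inequality \eqref{interp} gives $\|p_M\|_\cP\lesssim M^{1/12}$, which is summable over $M<1$.
\end{proof}

\section{The linearized equation}
We work with the weight $e^x$. When applied to a function $w$, the operator $\pa_x$ acts on $e^xw$ with the symbol $\mu=i\xi-1$. It is therefore invertible, with $\pa_x^{-1}=-\int_x^\infty$, and $A$ acts with the symbol $\mu^3-4\mu-3|\eta|^2/\mu$. The real part of this symbol is $3\Lambda^2$, where
$$
\Lambda^2=|\mu|^2+|\eta|^2/|\mu|^2\ge\max(1+\xi^2,\,2|\eta|).
$$
We set $\|w\|_{E^j}=\|e^xw\|_{H^j(\R^3)}$ and $\|w\|_{E^j_\pm}=\|\Lambda(D)^{\pm1}e^xw\|_{H^j(\R^3)}$. Then
\begin{equation}\label{minus}
\|G\|_{E^j_-}+\|G_x\|_{E^j_-}+\|\pa_x^{-1}\nabla G\|_{E^j_-}\lesssim\|G\|_{E^j},\qquad\|\nabla G\|_{E^j_-}\lesssim\|G_x\|_{E^j}\lesssim\|G\|_{E^j_+}.
\end{equation}
If $w(0)=0$, the energy estimate gives
\begin{equation}\label{energy}
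\|w\|_{L^\infty_TE^j}+\|w\|_{L^2_TE^j_+}\lesssim\|w_t+Aw\|_{L^2_TE^j_-}.
\end{equation}

Let $\cL r=-Ar-6\pa_x(\vp r)$. After a Fourier transform in $y$, this operator becomes
$$\cL_\eta=\cL_0+3|\eta|^2\pa_x^{-1},\qquad \cL_0=-\pa_x(\pa_x^2-4+6\vp),$$
acting on $\cH=L^2(e^{2x}dx)$. We denote by $\cH_\pm$ the corresponding fibers of $E^0_\pm$. By \eqref{sol}, the functions $e_1=-\vp'$ and $e_2=\pa_c\vp_c|_{c=4}$ satisfy $\cL_0e_1=0$ and $\cL_0e_2=e_1$. Lemma \ref{spec} will show that the spectral projection of $\cL_0$ at zero has the form
\begin{equation}\label{Pi0}
\Pi_0r=\ell_1(r)e_1+\ell_2(r)e_2,\qquad\ell_2(r)=\int r\vp\,dx .
\end{equation}
We write $\ell=(\ell_1,\ell_2)$. Let $\PP$ be the Fourier projection on $|\eta|\le\eta_0$, where $\eta_0>0$ is a small absolute constant.

\begin{pro}\label{lin}
Let $w\in C^1([0,T];E^j)$ for all $j$, and let $a,b\in C^1([0,T];\PP L^2(\R^2))$. Assume that $w,a,b$ vanish at $t=0$, that
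\begin{equation}\label{ode}
a_t=b+\gamma_1,\qquad b_t=\gamma_2,\qquad\text{where }\gamma=\PP\ell(w),
\end{equation}
and that $r=w+ae_1+be_2$ solves $r_t=\cL r+F$. Assume also that
$$\ell_2(F)=\pa_tg_0+\nabla\cdot g_1+g_2,\qquad g_0\in C([0,T];L^2).$$
Set
\begin{align*}
\cN&=\|w\|_{L^\infty_TE^k}+\|w\|_{L^2_TE^k_+}+\|(\nabla a,b)\|_{L^\infty_TL^2}+\|(\nabla^2a,\nabla b)\|_{L^2_TL^2},\\
\cF&=\|F\|_{L^2_TE^k_-}+\|g_0\|_{L^\infty_TL^2}+\|(g_0,g_1)\|_{L^2_TL^2}+\|g_2\|_{L^{4/3}_TL^{4/3}}.
\end{align*}
Then $\cN\lesssim\cF$.
\end{pro}

\subsection{The spectrum}
The eigenvalues below are those found in \cite{Bu,APS,M1}. We give a proof in the form we need. Put
$$
\lambda_\pm(\eta)=\pm4i|\eta|\sqrt{1\pm i|\eta|},\qquad\text{so that}\qquad{\rm Re}\,\lambda_\pm=-\frac{2|\eta|^2}{{\rm Re}\sqrt{1+i|\eta|}}.
$$

\begin{lem}\label{spec}
For ${\rm Re}\,\lambda\ge-1$ and $\lambda\ne\lambda_\pm(\eta)$, the resolvent $(\lambda-\cL_\eta)^{-1}$ exists and is bounded from $\cH_-$ to $\cH_+$. The bound is uniform if ${\rm Re}\,\lambda\ge0$ and $(\lambda,\eta)$ stays away from $(0,0)$. For small $\eta$, the numbers $\lambda_\pm(\eta)$ are eigenvalues. The eigenvalue $0$ of $\cL_0$ has algebraic multiplicity two, and \eqref{Pi0} holds.
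\end{lem}

\begin{proof}
The symbol of $(\lambda+A)^{-1}$ is at most $1/(2\Lambda^2)$ in modulus. The operator $Kr=6(\lambda+A)^{-1}\pa_x(\vp r)$ is thus compact on $\cH$, continuous in $(\lambda,\eta)$ and analytic in $\lambda$. Its norm tends to zero as $|\lambda|+|\eta|\to\infty$. Indeed, the symbol of $(\lambda+A)^{-1}\pa_x$ is $O(1/\Lambda)$, and it tends to zero on bounded sets of $(\xi,\eta)$ as $|\lambda|\to\infty$.

The equation $(\lambda-\cL_\eta)r=F$ reads $(1+K)r=(\lambda+A)^{-1}F$, and it implies $\|r\|_{\cH_+}\lesssim\|r\|_\cH+\|F\|_{\cH_-}$. By the Fredholm alternative and compactness in $(\lambda,\eta)$, the first two assertions reduce to locating the eigenvalues.

Let $\cL_\eta r=\lambda r$ with $r\ne0$. Then $q=\pa_x^{-1}r$ lies in $e^{-x}H^\infty(\R)$ and solves
\begin{equation}\label{edo}
P(\pa_x)q+6(\vp q')'=0,\qquad P(\mu)=\mu^4-4\mu^2+\lambda\mu-3|\eta|^2 .
\end{equation}
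For ${\rm Re}\,\lambda\ge-1$, the polynomial $P$ has no root on the line ${\rm Re}\,\mu=-1$. It therefore has exactly one root to the left of this line, as it does for $(\lambda,\eta)=(0,0)$. From now on $\mu$ denotes this root. Since $\vp$ decays, the solutions of \eqref{edo} which are $O(e^{-x})$ at $+\infty$ together with their derivatives form a one-dimensional space, by the roughness of exponential dichotomies \cite{Co}. This space is spanned by
\begin{equation}\label{explicit}
q_\mu=\Big(\mu^2+\frac{|\eta|^2}{\mu^2}+4\Big)e^{\mu x}-4(e^{\mu x}\tanh x)'.
\end{equation}
To check that $q_\mu$ solves \eqref{edo}, use $2\tanh'=\vp$, $\vp'=-2\vp\tanh$, $\vp''=4\vp-3\vp^2$ and $P'(\mu)=3\mu^3-4\mu+3|\eta|^2/\mu$. One finds that $4P(\pa_x)(e^{\mu x}\tanh x)$ and $6\vp q_\mu'$ both equal
$$
e^{\mu x}\big[(6\mu^3+24\mu+6|\eta|^2/\mu)\vp+12\mu^2\vp'-24\mu\vp^2-12\vp\vp'\big].
$$

As $x\to-\infty$, we have $e^{-\mu x}q_\mu=(\mu+2)^2+|\eta|^2/\mu^2+O(e^{2x})$. So $q_\mu\in\cH$ forces $\mu(\mu+2)=\pm i|\eta|$, that is $\mu=-1-\sqrt{1\pm i|\eta|}$. Then $P(\mu)=0$ gives
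$$\lambda=-4\mu(\mu+1)(\mu+2)=\lambda_\pm(\eta).$$
Conversely, for small $\eta$ this value of $\mu$ is close to $-2$, and $q_\mu'$ is an eigenfunction in $\cH$.

Finally, $0$ is an isolated eigenvalue of $\cL_0$ of finite algebraic multiplicity, by the analytic Fredholm theorem. We have just seen that the kernel is one-dimensional. The form $r\mapsto\int r\vp$ vanishes on the range of $\cL_0$. Since $\int\vp_c^2=\frac23c^{3/2}$, it takes the value $1$ on $e_2$. So the Jordan chain $e_1,e_2$ cannot be extended. The range of $\cL_0$ contains $e_1$ and $\ker\Pi_0$, which gives \eqref{Pi0}.
\end{proof}

\subsection{Proof of Proposition \ref{lin}}
We take the Fourier transform in $y$ without changing notation. For $|\eta|\le\eta_0$, let $\Pi_\eta$ be the Riesz projection of $\cL_\eta$ associated with the circle $|\lambda|=1/2$. It has rank two, and it is analytic in $|\eta|^2$ as a map from $e^{-x}H^{-1}$ to $e^{-x}H^1$.

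\smallskip\noindent{\bf 1.} \emph{The non-resonant part.} Let $r^\perp=(1-\Pi_\eta)r$ for $|\eta|\le\eta_0$, and $r^\perp=r$ otherwise. The corresponding part of the resolvent is analytic on ${\rm Re}\,\lambda\ge0$, and it is bounded there from $\cH_-$ to $\cH_+$ uniformly in $\eta$. This follows from Lemma \ref{spec}, together with the maximum principle in $|\lambda|\le1/2$ when $|\eta|\le\eta_0$.

Extend $F$ by zero for $t>T$ and take the Laplace transform in time. The Paley-Wiener theorem gives $\|r^\perp\|_{L^2_TE^0_+}\lesssim\cF$. Then \eqref{energy} gives $\|r^\perp\|_{L^\infty_TE^0}\lesssim\cF$.

\smallskip\noindent{\bf 2.} \emph{The resonant part.} For $|\eta|\le\eta_0$, write $\Pi_\eta r=\alpha_1\Pi_\eta e_1+\alpha_2\Pi_\eta e_2$. Then
$$
\alpha_t=B(\eta)\alpha+\ell(F)+O(|\eta|^2\|F\|_{\cH_-}),\qquad B(\eta)=\begin{pmatrix}0&1\\0&0\end{pmatrix}+O(|\eta|^2).
$$
The eigenvalues of $B(\eta)$ are $\lambda_\pm(\eta)$. Computing the determinant gives $B_{21}=-16|\eta|^2+O(|\eta|^4)$. The vector $Z=(|\eta|\alpha_1,\alpha_2-g_0)$ therefore satisfies
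$$
Z_t=\tilde B(\eta)Z+O\big(|\eta|(\|F\|_{\cH_-}+|g_0|+|g_1|)+|g_2|\big),\qquad
\tilde B=|\eta|\begin{pmatrix}0&1\\-16&0\end{pmatrix}+O(|\eta|^2),
$$
where $\tilde B$ is conjugate to $B$. The leading matrix has distinct eigenvalues, so $\tilde B$ is diagonalized by a change of basis which is bounded, together with its inverse, uniformly in $\eta$. Moreover ${\rm Re}\,\lambda_\pm\le-|\eta|^2$.

Let $\mathcal Z=\|Z\|_{L^\infty_TL^2_\eta}+\||\eta|Z\|_{L^2_TL^2_\eta}$. The energy estimate in the diagonal basis and the Hausdorff-Young inequality for $g_2$ give
$$
\mathcal Z^2\lesssim\cF^2+\cF\big(\||\eta|Z\|_{L^2_TL^2_\eta}+\|Z\|_{L^4_TL^{4/3}_\eta}\big).
$$
On $\R^2$, splitting at $|\eta|=R$ gives $\|Z\|_{L^{4/3}}\lesssim R^{1/2}\|Z\|_{L^2}+R^{-1/2}\||\eta|Z\|_{L^2}$. Optimizing in $R$, we obtain $\|Z\|_{L^4_TL^{4/3}_\eta}\lesssim\mathcal Z$. Hence $\mathcal Z\lesssim\cF$, and the same bounds hold for $(|\eta|\alpha_1,\alpha_2)$.

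\smallskip\noindent{\bf 3.} \emph{Return to $w,a,b$.} Let
$$r^\flat=\PP r-\alpha_1e_1-\alpha_2e_2=\PP r^\perp+O(|\eta|^2|\alpha|).$$
By the first two steps, $r^\flat$ and $|\eta|^2\PP r$ are $O(\cF)$ in $L^2_TE^0\cap L^\infty_TE^0$. We have $\gamma=\PP\ell(r)-(a,b)$ and $\ell(\cL_0r)=(\ell_2(r),0)$. So \eqref{ode} gives
$$
\gamma_t=\begin{pmatrix}-1&1\\0&-1\end{pmatrix}\gamma+\PP\ell\big(3|\eta|^2\pa_x^{-1}r+F\big),\qquad\gamma(0)=0 .
$$
Thus $\gamma$ is $O(\cF)$ in $L^2_TL^2\cap L^\infty_TL^2$. The identities
$$
(a,b)=\alpha+\ell(r^\flat)-\gamma,\qquad w=(1-\PP)r^\perp+(1-\Pi_0)r^\flat+\gamma_1e_1+\gamma_2e_2
$$
now give the required bounds on $a$ and $b$, and also $\|w\|_{L^2_TE^0}\lesssim\cF$. Lastly,
$$
w_t+Aw=F-6\pa_x(\vp w)-\gamma_1e_1-\gamma_2e_2-3\Delta_ya\,\pa_x^{-1}e_1-3\Delta_yb\,\pa_x^{-1}e_2 .
$$
By \eqref{energy}, the two norms of $w$ in $\cN$ are $\lesssim\cF+\|w\|_{L^2_TE^k}$. Since $\Lambda\to\infty$ at infinity, $\|w\|_{E^k}\le\delta\|w\|_{E^k_+}+C_\delta\|w\|_{E^0}$ for every $\delta>0$. Taking $\delta$ small proves Proposition \ref{lin}. \qed

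\section{Proof of Theorems \ref{theo1} and \ref{theo2}}
Until Subsection \ref{end} we assume that $v_0\in H^\infty$, with $\ve=\|v_0\|_{H^k}$ small. The time $T$ is smaller than the maximal time of existence of $u$.

\subsection{Decomposition of the solution}
Let $z$ be given by Lemma \ref{small}, and let $h=u-\vp-z$. Then $h(0)=0$ and
\begin{equation}\label{heq}
h_t+Ah+3\pa_x\big((h+2z+2\vp)h\big)+6\pa_x(\vp z)=0 .
\end{equation}

\begin{lem}
We have $h\in C^1([0,T];E^j)$ for every $j$, and \eqref{heq} holds in these spaces, with the operator $A$ of Section 4.
\end{lem}

\begin{proof}
Let $\rho_n(x)=e^{3x}/(1+e^{3x}/n)$. These weights are bounded and increasing, and their derivatives are $O(\rho_n)$ uniformly in $n$. Apply \eqref{virial}, with $a=0$ and with the source term of \eqref{heq}, to $1_{|D_x|>\delta}h$. Drop the negative terms and let $\delta\to0$. After an integration by parts, we obtain
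$$
\int\rho_nh(t)^2\le C_T\int_0^t\Big(\int\rho_nh^2+\|z\|_{H^1}^2\Big)ds .
$$
By Gronwall's lemma, $e^{3x/2}h\in L^\infty_TL^2$. Interpolation with $h\in C([0,T];H^\infty)$ gives $h\in C([0,T];E^j)$.

For $t\ge0$, the symbol $e^{it\omega}$ is bounded and holomorphic in the strip $0<{\rm Im}\,\xi<1$. By the Paley-Wiener theorem, $U(t)$ thus coincides on $L^2\cap E^0$ with the semigroup generated by $-A$ on $E^0$. So the Duhamel formula for \eqref{heq} holds in each $E^j$, and the lemma follows.
\end{proof}

For a function $g$ we write $\tilde g=g(t,x+a,y)$ and $g^a=g(t,x-a,y)$. We set
$$
c=4+b,\qquad w=(\vp+h)^\sim-\vp_c,\qquad\psi=\vp_c-\vp .
$$
With this definition of $w$, the system \eqref{ode} is an ordinary differential equation for the real pair $(a,b)\in(\PP L^2)^2$. Its vector field is continuous in $t$, and Lipschitz on bounded subsets of $\{\|b\|_{L^\infty}<1\}$. We \emph{define} $(a,b)$ as its maximal solution with zero initial data, and we take $T$ below its existence time as well. Then $w(0)=0$, and the function $v$ in \eqref{dec} is
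$$v=u-\vp_c^a=z+w^a.$$

Let $\cN=\cN(T)$ be as in Proposition \ref{lin}, and put
$$
q^T=U(t)v_0-3I_T\pa_x(v^2+2\vp_c^av),\qquad\cM(T)=\ve+\cN(T)+\|q^T\|_{X^k}.
$$
By Corollary \ref{cor}, $\cM$ is continuous, and $\cM(0)\lesssim\ve$. In the next two subsections we assume that $\cM=\cM(T)$ is below a small fixed constant, and we prove that
\begin{equation}\label{boot}
\cM\lesssim\ve+\cM^2 .
\end{equation}

We first record some consequences of the definition of $\cN$. By Bernstein's inequality and the inequality $\|g\|_{L^4}^2\lesssim\|g\|_{L^2}\|\nabla g\|_{L^2}$ on $\R^2$,
\begin{equation}\label{par}
\|(\nabla a,b,a_t,\gamma)\|_{L^\infty_TL^2\cap L^4_TL^4\cap L^\infty_TL^\infty}+\|(\nabla^2a,\nabla b,\gamma)\|_{L^2_TL^2}\lesssim\cN .
\end{equation}
The same holds for all $y$-derivatives of these functions. In particular \eqref{adm} holds, $|b|\le1/2$, and the shifts $g\mapsto\tilde g$ and $g\mapsto g^a$ are bounded on $H^k$.

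The letter $\Gamma$ will denote any smooth function of $(x,b)$ which is $O(e^{-3|x|/2})$ together with all its derivatives. Thus $\vp_c$ and $\pa_c\vp_c$ have the form $\Gamma$, while $\psi$ and $\pa_c\vp_c-e_2$ have the form $b\Gamma$.

\subsection{Estimate of the radiation}
The function $\Psi=\psi^a$ has nonzero integral in $x$, so $\pa_x^{-1}\Delta_y\Psi$ is in general not in $L^2$. We therefore introduce the corrector
$$
\Theta=\Delta_y\Delta^{-1}\Psi,\qquad f=v+\Theta=u-\vp^a-\pa_x^2\Delta^{-1}\Psi .
$$
Both $\vp^a-\vp$ and $\pa_x^2\Delta^{-1}\Psi$ lie in the domain of $A$ on $L^2$, and
$$\pa_x^{-1}\Delta_y\vp^a=(|\nabla a|^2\vp'-\Delta_ya\,\vp)^a.$$
Using \eqref{sol} and \eqref{ode}, we find $f(0)=v_0$ and
\begin{equation}\label{feq}
f_t+Af=-3\pa_x(v^2+2\vp_c^av)+G_0+\Delta_y\Delta^{-1}\Psi_t+\pa_x\Delta^{-1}\nabla\cdot(\pa_x^2-7)\nabla\Psi,
\end{equation}
where
\begin{gather*}
G_0=\big(\gamma_1\vp_c'-\gamma_2\pa_c\vp_c+3\Delta_ya\,\vp-3|\nabla a|^2\vp'\big)^a,\\
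\Psi_t=(\gamma_2\pa_c\vp_c-a_t\psi_x)^a,\qquad\nabla\Psi=(\nabla b\,\pa_c\vp_c-\nabla a\,\psi_x)^a .
\end{gather*}
Each of these terms is a profile $\Gamma^a$, multiplied either by a function in $L^2_TL^2$ or by two functions in $L^4_TL^4$. Hence, by \eqref{par},
\begin{equation}\label{G}
\|G_0\|_{2,j}+\|\Psi_t\|_{2,j}+\|\nabla\Psi\|_{2,j}\lesssim\cN\qquad\text{for every }j.
\end{equation}

Let $f_1$ be the image by $I_T$ of the last three terms of \eqref{feq}, so that $f=q^T+f_1$ on $[0,T]$. Lemma \ref{source} provides $p_1\in\mathcal C$ with
\begin{equation}\label{f1}
\|f_1\|_{V^2H^k}+\|f_1-p_1\|_{Y^k}+\|p_1\|_\cP\lesssim\cN .
\end{equation}
Since $\|\Theta\|_{H^k}\le\|\Psi\|_{H^k}\lesssim\|b\|_{L^2}$, it follows that
\begin{equation}\label{vHk}
\|v\|_{L^\infty_TH^k}\lesssim\cM .
\end{equation}

We claim that $\|\Theta\|_\cP\lesssim\cN$. Indeed, $|\pa^\beta\Theta|\lesssim|\bx|^{-2}*|\pa^\beta\nabla\Psi|$. For the part $|\bx|\ge1$ of the kernel we use \eqref{conv} with $s=0$, since $\langle\bx\rangle^{-4/3}\in L^2_yL^\infty_x$. The part $|\bx|\le1$ is integrable, and there we use the Sobolev embedding on unit balls. This gives
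$$\|d^{2/3}\pa^\beta\Theta\|_{L^2_TL^\infty}\lesssim\|\nabla\Psi\|_{2,k+2},\qquad|\beta|\le k.$$
The claim follows from \eqref{G} and \eqref{interp}.

On $[0,T]$ we can now write $v=q+p$, with $q=q^T+f_1-p_1$ and $p=p_1-\Theta$. Then $\|q\|_{Y^k}+\|p\|_\cP\lesssim\cM$, and
$$
v^2=q^2+(2pv-p^2).
$$
We apply \eqref{bilX} to the first term. To the second we apply \eqref{pot}, \eqref{vHk} and \eqref{kato2}. For the interaction with the soliton, \eqref{zloc} gives
$$\|\vp_c^av\|_{2/3,k}\lesssim\|z\|_{-2/3,k}+\|w\|_{L^2_TE^k}\lesssim\ve+\cN,$$
and we use \eqref{kato2} again. Altogether,
\begin{equation}\label{rad}
\|q^T\|_{X^k}\lesssim\ve+\cN+\cM^2 .
\end{equation}

\subsection{Estimate near the soliton}
The shift $g\mapsto\tilde g$ turns $\pa_t$ into $\pa_t-a_t\pa_x$ and $\nabla$ into $\nabla-\nabla a\,\pa_x$. By \eqref{heq}, the function $R=\vp_c+w$ therefore solves
$$
R_t+AR+3\pa_x(R^2+2R\tilde z)=(a_t-3|\nabla a|^2)R_x+6\nabla a\cdot\nabla R+3\Delta_ya\,R .
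$$
Using \eqref{sol} and \eqref{ode}, we see that $r=w+ae_1+be_2$ solves $r_t=\cL r+F$, where $F=F_1+F_2+F_3$ and
\begin{align*}
F_1={}&-6\pa_x(\vp\tilde z),\\
F_2={}&\gamma_1\psi_x-\gamma_2(\pa_c\vp_c-e_2)+3\Delta_ya\,\psi+6\nabla a\cdot\nabla b\,\pa_c\vp_c\\
&-3|\nabla a|^2\vp_c'-3\pa_x^{-1}\nabla\cdot\big((\pa_c\vp_c-e_2)\nabla b\big),\\
F_3={}&\pa_x\big[(a_t-3|\nabla a|^2)w-6\psi(w+\tilde z)-3w(w+2\tilde z)\big]+6\nabla\cdot(w\nabla a)-3\Delta_ya\,w .
\end{align*}
We estimate the contribution of each of these terms to $\cF$.

\smallskip\noindent{\bf 1.} \emph{The term $F_2$.} Each of its terms is a product of two functions from \eqref{par} with a profile $\Gamma$, preceded in the last term by $\pa_x^{-1}\nabla$. So $\|F_2\|_{L^2_TE^k_-}\lesssim\cN^2$, by \eqref{minus} and the $L^4$ bounds.

The term $|\nabla a|^2\vp_c'$ is odd in $x$, so it does not contribute to $\ell_2(F_2)$. Every other term contains one of the factors $\gamma$, $\nabla^2a$, $\nabla b$, which lie in $L^2_TL^2$ together with their derivatives. Therefore $\|\ell_2(F_2)\|_{L^{4/3}_TL^{4/3}}\lesssim\cN^2$.

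\smallskip\noindent{\bf 2.} \emph{The term $F_3$.} Since $w+2\tilde z=\tilde v+\tilde z$, estimate \eqref{vHk} and the algebra property of $H^k$ give
$$\|w(w+2\tilde z)\|_{E^k}\lesssim\cM\|w\|_{E^k}.$$
With \eqref{minus}, \eqref{par} and \eqref{zloc}, this yields $\|F_3\|_{L^2_TE^k_-}\lesssim\cM^2$. Next let
$$
n(t,y)=\sum_{|\beta|\le1}\|e^x\pa^\beta w\|_{L^2_x}+\|e^{-|x|}\tilde z\|_{L^2_x}.
$$
As $k\ge3$, this function is $O(\cM)$ in $L^2_TL^2$ and in $L^\infty_TL^\infty$, hence also in $L^4_TL^4$. Integrating by parts in $x$, we get
$$
|\ell_2(F_3)|\lesssim\big(|a_t|+|\nabla a|+|\nabla^2a|+|b|+n\big)\,n .
$$
So $\|\ell_2(F_3)\|_{L^{4/3}_TL^{4/3}}\lesssim\cM^2$.

\smallskip\noindent{\bf 3.} \emph{The term $F_1$.} By \eqref{zloc}, $\|F_1\|_{L^2_TE^k_-}\lesssim\ve$. We have no $L^{4/3}$ bound on $\ell_2(F_1)=6\int\vp\vp'\tilde z\,dx$, so we use the equation of $z$. Multiply \eqref{zeq} by $\vp^a$ and integrate in $x$. Since $\vp'''-4\vp'=-6\vp\vp'$, we obtain $\ell_2(F_1)=\pa_tg_0+\nabla\cdot g_1+g_2$, with
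$$
g_0=-\int\vp\tilde z\,dx,\qquad g_1=-3\int\vp\widetilde W\,dx,\qquad g_2=\int\vp'\big(3\tilde z^2-a_t\tilde z-3\nabla a\cdot\widetilde W\big)dx .
$$
By Lemma \ref{small}, the norms of $g_0$ and $g_1$ which occur in $\cF$ are $O(\ve)$. As in the previous step, $g_2$ is $O(\cM^2)$ in $L^{4/3}_TL^{4/3}$.

\smallskip
Proposition \ref{lin} now gives $\cN\lesssim\ve+\cM^2$. Together with \eqref{rad}, this proves \eqref{boot}.

\subsection{Global existence and scattering}\label{end}
If $\ve_0$ is small, \eqref{boot} and the continuity of $\cM$ give $\cM(T)\lesssim\ve$ as long as $u$ and $(a,b)$ exist. Then $\|b(t)\|_{L^\infty}\le1/2$ and $\|a(t)\|_{L^2}\lesssim\ve t$. By \eqref{vHk},
\begin{equation}\label{growth}
\|u(t)-\vp\|_{H^k}\lesssim\ve(1+t).
\end{equation}
Hence $u$ and $(a,b)$ exist for all $t\ge0$. Estimates \eqref{main1} and \eqref{main2} follow from \eqref{vHk}, \eqref{par}, \eqref{zloc} and the bound on $w$. By \eqref{f1} and \eqref{rad}, we also have
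\begin{equation}\label{var}
\sum_i\|U(-t_i)f(t_i)-U(-t_{i-1})f(t_{i-1})\|_{H^k}^2\lesssim\ve^2\qquad\text{for all }0\le t_0<t_1<\cdots.
\end{equation}

Now let $v_0\in H^k$. Approximate it by data $v_0^n\in H^\infty$ with $\|v_0^n\|_{H^k}\le\ve$. Continuous dependence and \eqref{growth} show that $u$ exists for all $t\geq0$, and that $u^n-u\to0$ in $H^k$ locally uniformly in time. The pairs $(a^n,b^n)$ are uniformly Lipschitz in $t$ with values in $\PP L^2$. A subsequence therefore converges for each $t$, weakly in $L^2$ and locally uniformly in $y$ with all derivatives. Define $v$, $\Psi$, $\Theta$ and $f$ from the limit $(a,b)$. Then $v^n(t)$ and $f^n(t)$ converge weakly in $H^k$ to $v(t)$ and $f(t)$. So \eqref{main1}, \eqref{main2} and \eqref{var} pass to the limit. Existence for negative times follows by symmetry, and Theorem \ref{theo1} is proved.

We turn to Theorem \ref{theo2}. The function $t\mapsto\|(\nabla^2a,\nabla b)(t)\|_{L^2}$ is Lipschitz and square integrable, so it tends to zero. By Bernstein's inequality,
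$$
\|(\nabla a,b)(t)\|_{L^\infty}^2\lesssim\|(\nabla a,b)(t)\|_{L^4}^2\lesssim\ve\|(\nabla^2a,\nabla b)(t)\|_{L^2}\longrightarrow0 .
$$
Consequently $\|\nabla\Psi(t)\|_{H^k}\to0$. Splitting the frequencies at $|\xi|=\delta$, we get
$$
\|\Theta(t)\|_{H^k}\lesssim\delta^{1/2}\|b(t)\|_{L^2}+\delta^{-1}\|\nabla\Psi(t)\|_{H^k}\qquad\text{for every }\delta>0.
$$
So $\Theta(t)\to0$ in $H^k$. By \eqref{var}, $U(-t)f(t)$ has a limit $v_+$ in $H^k$. Since $v=f-\Theta$, we conclude that $\|v(t)-U(t)v_+\|_{H^k}\to0$.

Finally, $\|U(t)v_+\|_{L^\infty}\to0$. When $\hat v_+\in C_c^\infty(\{\xi\ne0\})$, this follows from the dispersive estimate for the Schr\"odinger group in $y$. The general case follows by density, since $H^k\subset L^\infty$. This gives the last assertion of Theorem \ref{theo2}. \qed

\end{document}
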